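\documentclass[reqno,11pt]{amsart}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\CT}{\operatorname{CT}}
\newcommand{\GC}{\Gamma_{\mathbb{C}}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\bg}{\mathbf{g}}
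\newcommand{\bh}{\mathbf{h}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\newcommand{\ab}{|\cdot|}

\begin{document}
\title[Miyawaki lifts and tensor $L$-functions]{The inner product formula for Miyawaki lifts and special values of $L$-functions for $\Sp_{2r}\times\GL_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an inner product formula of Rallis type for the Miyawaki lifting from $\Sp_{2r}$ to $\Sp_{2r+4n}$ over a number field, for all $r\ge1$ and $n\ge0$. It expresses the norm of the lift of a cuspidal representation $\pi$, which need not be generic, in terms of $L(n+\frac12,\pi\times\tau)$. For $n=0$ this is a central value formula. As applications we prove Ikeda's conjecture on the Petersson norm of Miyawaki lifts in all degrees, and Atobe's non-vanishing conjecture for tempered Hilbert--Siegel forms of integral weight.
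\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Let $F$ be a number field with adele ring $\A$, and let $\pi$ and $\tau$ be irreducible cuspidal automorphic representations of $\Sp_{2r}(\A)$ and of a general linear group. For generic $\pi$, an integral representation of $L(s,\pi\times\tau)$ was given in \cite{GRS}. Holomorphic Siegel cusp forms of degree $r\geq2$ are never generic. To reach such forms, the Whittaker model was replaced in \cite{GJRS} by a Fourier--Jacobi model, and Shen \cite{Sh} found the formula for Whittaker--Shintani functions on which the unramified computation rests. The generalized doubling integrals of \cite{CFGK} later removed the need for any model. These integrals give the meromorphic continuation. The next question is what the special values mean, and above all the central value.

For $\tau$ on $\GL_2$ an answer was proposed by Ikeda \cite{Ik2}. He restricted his lift of an elliptic cusp form \cite{Ik1} to $\Sp_{2r}\times\Sp_{2r+4n}$ and used it as a kernel function. The resulting correspondence is the Miyawaki lifting. Ikeda conjectured that the square of the norm of the lift of $\pi$ is $L(n+\frac12,\pi\times\tau)$, up to explicit factors \cite[Conjecture 5.1]{Ik2}. In the literature the conjecture is proved for $r=0$, by Katsurada and Kawamura \cite{KK}, and for $(r,n)=(1,0)$, by Ichino \cite{Ic} (see also \cite{Xu}). A weak version is proved in \cite{IKK}, and Ito \cite{It} restated the conjecture in terms of local integrals. Atobe \cite{At} extended the lifting to Hilbert--Siegel forms of any level and conjectured a criterion for its non-vanishing. He derived cases of this criterion from the Gan--Gross--Prasad conjecture and a further hypothesis. In this paper we prove the norm formula for all $r$ and $n$, in an adelic form.

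The plan is that of the Rallis inner product formula for theta lifts (see \cite{GQT}). Ginzburg and Soudry \cite{GS} proposed carrying it over to kernels attached to $\tau$, with \cite{CFGK} in place of the doubling method. Their kernels are residual, so their integrals need regularization, and they state as conjectures a Siegel--Weil formula and a substitute for the multiplicativity of theta series. We take from them the shape of the integral \eqref{eq:I} and of its Siegel--Weil section. Propositions \ref{pro:SW} and \ref{pro:unfold} are the analogues of their two conjectures for a cuspidal kernel. The passage from the unitary axis to other points by constant terms is modelled on \cite{GQT}.

There are two main difficulties. First, when $n$ is small compared with $r$, the Eisenstein series does not converge, and it could differ from the integral of the kernel by a square-integrable form. We exclude this by showing that such a form would give another Eisenstein series a double pole where only a simple pole is possible. Second, the local doubling integrals have to be evaluated far outside their range of absolute convergence. We do this by an $L^2$-estimate. Arthur's classification is not used.

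\subsection{}
Fix $r\ge1$ and $n\ge0$, and put $N=2r+2n$. Let $\tau$ be an irreducible cuspidal representation of $\GL_2(\A)$ with trivial central character. Let $S$ be a finite set of places containing the archimedean places and those where $F/\mathbb Q$ or $\tau$ ramifies. For $v\notin S$ write $\tau_v=\chi_v\times\chi_v^{-1}$. For even $M$, let $\mathrm I_M(\chi_v)$ be the representation of $\Sp_{2M}(F_v)$ obtained by normalized induction from the character $\chi_v\circ\det$ of the Siegel parabolic subgroup. It is irreducible by \cite{KR}, since the exponent of $\chi_v$ lies in $(-\frac12,\frac12)$. An irreducible square-integrable automorphic representation of $\Sp_{2M}(\A)$ is \emph{of type $\tau[M]$} if its component at every $v\notin S$ is $\mathrm I_M(\chi_v)$.

Let $\Theta$ be a \emph{cuspidal} representation of $\Sp_{2N}(\A)$ of type $\tau[N]$. The lifts of Ikeda \cite{Ik1} and, in even degree, of Ikeda--Yamana \cite{IY} are examples. Put $G=\Sp_{2r}$ and $G'=\Sp_{2r+4n}$, so that $G\times G'\subset\Sp_{2N}$. Let $\pi$ be an irreducible cuspidal representation of $G(\A)$, unramified outside $S$. The Miyawaki lift of $\phi\in\pi$ by $\theta\in\Theta$ is
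\[
\cM(\theta,\phi)(g')=\int_{G(F)\backslash G(\A)}\theta(g,g')\overline{\phi(g)}\,dg,\qquad g'\in G'(\A).
\]
We use Tamagawa measures, and $\pair{\,}{}$ is the Petersson product. The measure on $G(F_S)$ is the one for which the complementary measure gives volume $1$ to the standard maximal compact subgroup $K^S$ outside $S$. Put
\[
d^S(s)=L^S(s+r+\tfrac12,\tau)\prod_{j=1}^r\zeta^S(2s+2j)\,L^S(2s+2j-1,\tau,\Ad),
\]
and let $\kappa=\frac12$ if $n=0$ and $\kappa=1$ if $n>0$.

\begin{thm}\label{thm:main}
Assume that $\pi_v$ is tempered for $v\in S$. Let $\theta_1,\theta_2\in\Theta$ and $\phi_1,\phi_2\in\pi$ be $K$-finite and $K^S$-fixed.
\begin{enumerate}
\item The integral
\[
Z_S=\int_{G(F_S)}\pair{g\theta_1}{\theta_2}\overline{\pair{g\phi_1}{\phi_2}}\,dg
\]
converges absolutely. If it is non-zero for some choice of the vectors, then $L^S(s,\pi\times\tau)$ is holomorphic at $s=n+\frac12$.
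\item If $L^S(s,\pi\times\tau)$ is holomorphic at $s=n+\frac12$, then
\[
\pair{\cM(\theta_1,\phi_1)}{\cM(\theta_2,\phi_2)}
=\kappa\,\frac{L^S(n+\frac12,\pi\times\tau)}{d^S(n)}\prod_{i=N-r+1}^{N}\zeta^S(2i)\cdot Z_S .
\]
\end{enumerate}
\end{thm}

No temperedness is assumed outside $S$. We do not treat kernels of odd degree, which live on the metaplectic group.

Now let $k\geq1$ be such that $l=k+n+r$ is even. Let $\ff\in S_{2k}(\mathrm{SL}_2(\Z))$ be a normalized eigenform, $\bh$ a corresponding form in the Kohnen plus space, and $\FF\in S_l(\Sp_{2N}(\Z))$ the Ikeda lift of $\bh$. For a Hecke eigenform $\bg\in S_l(\Sp_{2r}(\Z))$ put
\[
\FF_\bg(Z')=\int_{\Sp_{2r}(\Z)\backslash\mathfrak H_r}\FF\begin{pmatrix}Z&0\\0&Z'\end{pmatrix}\overline{\bg(Z)}(\det Y)^l\,d\mu(Z),
\]
where $Z=X+iY$ and $d\mu=(\det Y)^{-r-1}dXdY$. (Ikeda writes $\overline{\bg(-\bar Z)}$ in place of $\bg(Z)$; this form has the same norm and eigenvalues.) In any degree, $(\,,)$ denotes the Petersson product defined by $d\mu$ on a fundamental domain. With $\GC(s)=2(2\pi)^{-s}\Gamma(s)$, put $\tilde\xi(s)=\GC(s)\zeta(s)$ and
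\begin{gather*}
\Lambda(s,\ff)=\GC(s)L(s,\ff),\qquad \tilde\Lambda(s,\Ad\,\ff)=\GC(s)\GC(s+2k-1)L(s,\Ad\,\ff),\\
\Lambda(s,\st(\bg)\otimes\ff)=\GC(s)\prod_{i=0}^{r-1}\GC(s+k+n+i)\GC(s-k+n+1+i)\cdot L(s,\st(\bg)\otimes\ff).
\end{gather*}
The central point of the last function is $s=k$.

\begin{thm}\label{thm:ikeda}
For all $r\ge1$, $n\ge0$ and all $\ff,\bg$ as above,
\begin{equation}\label{eq:classical}
\frac{(\FF_\bg,\FF_\bg)}{(\FF,\FF)(\bg,\bg)}=
\frac{\kappa\,2^{1-r(2n+r-1)}\,\Lambda(k+n,\st(\bg)\otimes\ff)}
{\Lambda(k+n+r,\ff)\prod_{i=n+1}^{n+r}\tilde\Lambda(2i-1,\Ad\,\ff)\,\tilde\xi(2i)}.
\end{equation}
Consequently Ikeda's conjecture holds: there is an integer $\alpha$, depending only on $k,n,r$, such that
\begin{equation}\label{eq:ikeda}
\Lambda(k+n,\st(\bg)\otimes\ff)\prod_{i=1}^n\tilde\Lambda(2i-1,\Ad\,\ff)\,\tilde\xi(2i)
=2^\alpha\,\frac{(\ff,\ff)}{(\bh,\bh)}\frac{(\FF_\bg,\FF_\bg)}{(\bg,\bg)}.
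\end{equation}
\end{thm}

Thus $\FF_\bg\ne0$ exactly when $L(k+n,\st(\bg)\otimes\ff)\ne0$. If $n\ge1$ and $\bg$ satisfies the Ramanujan conjecture, for instance if $r=1$, the Euler product converges absolutely at $k+n$ and the lift never vanishes. Corollary \ref{cor:atobe} extends this to totally real fields and arbitrary level.

\textbf{Section \ref{sec:not}} fixes notation and recalls the doubling integral. \textbf{Section \ref{sec:four}} describes some Fourier coefficients of forms of type $\tau[M]$. In \textbf{Section \ref{sec:tower}} we build a tower of residual representations over $\Theta$, and in \textbf{Section \ref{sec:SW}} we prove a Siegel--Weil formula for it. \textbf{Section \ref{sec:unfold}} relates one side of that formula to Miyawaki lifts. \textbf{Sections \ref{sec:local}} and \textbf{\ref{sec:section}} relate the other side to matrix coefficients of $\Theta$. Theorem \ref{thm:main} is proved in \textbf{Section \ref{sec:proof}}, and its applications in \textbf{Section \ref{sec:app}}.

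\section{Notation}\label{sec:not}

Let $\psi$ be the standard character of $F\backslash\A$, and give each $F_v$ the self-dual measure. We write $[H]=H(F)\backslash H(\A)$. All symplectic spaces come from unimodular lattices over $\Z$, and the decompositions and maps fixed below are defined over $\Z$. This determines the compact groups $K^S\subset K$ and the measures on unipotent groups over $F_S$.

\medskip\noindent(A) \textbf{Groups.}
In a symplectic space $\WW$, let $ww'\in\mathfrak{sp}(\WW)$ be the map $v\mapsto\pair vw w'+\pair v{w'}w$. For subspaces $A,B$, let $AB$ be the span of the $ab$. An isotropic subspace $X$ has stabilizer $P(X)$, with unipotent radical $U(X)=\exp(XX^\perp)$. In any symplectic group, $Q_i$ is the standard parabolic subgroup with Levi subgroup $\GL_2^i\times\Sp$.

Write $\Sp_{2N}=\Sp(W)$, where $W=W_1\perp W_2$, $G=\Sp(W_1)$ and $G'=\Sp(W_2)$. Let $\VV_j$ be a symplectic space of dimension $4j$, let $H_j=\Sp(\VV_j)$, and let $P$ be its Siegel parabolic subgroup. We regard $H_j\times\Sp(W)$ as a subgroup of $\Sp(\VV_j\perp W)$.

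\medskip\noindent(B) \textbf{Elements.}
The following is used for the doubling integral, in (D) and from Section \ref{sec:unfold} on. Put $m=2r$ and $H=H_m$, and write
\[
\VV_m=X\oplus V\oplus X^*,\qquad V=V_1\perp V_2.
\]
Here $X,X^*$ are dual isotropic subspaces of dimension $m$, the space $V_2$ is a copy of $W_1$, and $V_1$ is a copy of $W_1$ with the opposite form. Let $X'\subset V$ be the diagonal and $X''$ a Lagrangian complement of it. We take $P=P(L_0)\cap H$, where $L_0=X^*\oplus X'$. Put
\[
U=U(X)\cap H,\qquad U_0=\exp(XX+XX''),\qquad U_1=\exp(X'X'+X'W).
\]
Then $U=\exp(XX')U_0$ and $U\cap P=\exp(XX')$. The latter is the unipotent radical of the stabilizer of $X'$ in $\GL(L_0)$.

Fix an isomorphism $\iota:X\to V_1$. Embed $G\times G$ in $H$ by letting $(g_1,g_2)$ act by $g_i$ on $V_i$, by $\iota^{-1}g_1\iota$ on $X$, and dually on $X^*$. Write $\iota=y_0+A_0$ with $y_0:X\to X''$ and $A_0:X\to X'$; the map $y_0$ is an isomorphism. Let $y_1:X\to V_1\perp W_1$ be $x\mapsto(\iota x,\iota x)$; its image is isotropic. Define $y_2:X'\to X^*$ by $\pair{y_2x'}{x}=\pair{\iota x}{x'}$.

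\medskip\noindent(C) \textbf{Representations.}
Automorphic representations are spaces of smooth forms, with the Casselman--Wallach topology on the vectors of a given level. In Sections \ref{sec:tower} and \ref{sec:SW} all vectors are $K$-finite.

An automorphic form is \emph{supported on $\tau$} if it has cuspidal components only along the $Q_i$, and these lie in sums of representations induced from
\[
\tau\ab^{x_1}\otimes\dots\otimes\tau\ab^{x_i}\otimes(\text{cuspidal}),\qquad x\in\mathbb R^i,
\]
up to polynomials in the functions $\log|\det|$. The tuples $x$ are its \emph{exponents}. Such a form is square-integrable if and only if all partial sums $x_1+\dots+x_a$ of all its exponents are negative \cite[I.4.11]{MW}.

Let $\Delta_j$ be the Speh representation of $\GL_{2j}(\A)$ attached to $\tau$ \cite{MW89}. Its only exponent is $(-\frac{j-1}2,\dots,\frac{j-1}2)$. Put $\rho_j(s)=\Ind_P^{H_j}\Delta_j\ab^s$. A \emph{section} $f_s$ is a finite combination of $K$-finite standard sections with meromorphic coefficients, and $E(f_s)$ is its Eisenstein series.

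For Eisenstein series with non-cuspidal data we refer to \cite{BL}. Their constant terms are sums over Weyl elements, built from the constant terms of the inducing form. For a maximal parabolic subgroup this gives the \emph{shuffle rule}. Each exponent of the series is a shuffle of three sequences: an initial part of an exponent on the $\GL$ factor, the negative of the remaining part in reverse order, and an exponent on the $\Sp$ factor.

\medskip\noindent(D) \textbf{Functions and functionals.}
For any isotropic $X\subset\WW$ and $y\in\Hom(X,X^\perp/X)$, put $\psi_y(u)=\psi(\operatorname{tr}((u-1)y))$ for $u\in U(X)$. Thus $\psi_y(\exp xw)=\psi(\pair{yx}{w})$. For $p\in P(X)$ we have $\psi_y(p^{-1}up)=\psi_{py}(u)$, where $py=p\circ y\circ p^{-1}$. For rational $y$ and an automorphic function $\xi$ put
\[
\xi_y(g)=\int_{[U(X)]}\xi(ug)\psi_y(u)^{-1}du.
\]
Then $\xi_y(\gamma g)=\xi_{\gamma^{-1}y}(g)$ for $\gamma\in P(X)(F)$.

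Fix $\phi_1,\phi_2$ as in Theorem \ref{thm:main}. The doubling integral of a function $E$ of uniform moderate growth on $[H]$ is
\[
\cZ(E)=\int_{[G\times G]}E_\iota(g_1,g_2)\,\phi_2(g_1)\overline{\phi_1(g_2)}\,dg_1dg_2 .
\]
For a $K^S$-fixed $f\in\rho_m(s)$ put
\begin{align*}
\cW(f)(h)&=\int_{[\exp XX']}f(uh)\psi_\iota(u)^{-1}du,\\
\Phi(f;g)&=\int_{U_0(F_S)}\cW(f)(u(1,g))\psi_\iota(u)^{-1}du,\qquad
Z(f)=\int_{G(F_S)}\Phi(f;g)\overline{\pair{g\phi_1}{\phi_2}}\,dg .
\end{align*}
The last two integrals converge for $\re s\gg0$. In that range, by \cite[Theorem 1 and \S3]{CFGK}, every $K^S$-fixed section satisfies
\begin{equation}\label{eq:CFGK}
\cZ(E(f_s))=\frac{L^S(s+\frac12,\pi\times\tau)}{d^S(s)}\,Z(f_s).
\end{equation}
(Our $L_0$ lies in the open orbit, so the element $\delta$ of \cite{CFGK} does not appear.)

The integral $\cW$ is the Shalika coefficient of $\Delta_m$. It is invariant under the diagonal $\mathrm{SL}_m(\A)$ and is non-zero on $K^S$-fixed vectors \cite[\S2.2]{CFGK}. At every place, the continuous $(\exp XX',\psi_\iota)$-equivariant functionals on $\Delta_{m,v}$ form a line \cite[Theorem 4]{CFGoK}. So for pure tensors $\Phi$ and $Z$ are products of local integrals.

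\section{Fourier coefficients}\label{sec:four}

The next proposition says that forms of type $\tau[M]$ behave like theta functions along $U(X)$.

\begin{pro}\label{pro:small}
Let $\xi$ lie in a representation of $\Sp(\WW)(\A)$ of type $\tau[M]$. Let $X$ be isotropic, let $y\in\Hom(X,X^\perp/X)$ be rational with image $Y$, and let $\tilde Y$ be the preimage of $Y$ in $X^\perp$.
\begin{enumerate}
\item If $Y$ is not isotropic, then $\xi_y=0$.
\item If $Y$ is isotropic, then $\xi_y$ is left invariant under $U(\tilde Y)(\A)$.
\end{enumerate}
\end{pro}

\begin{proof}
Fix $v\notin S$. The representation $\mathrm I_M(\chi_v)$ consists of the sections of a line bundle on the variety of Lagrangians, and unipotent stabilizers act trivially on the fibres. By \cite[Theorem 6.9]{BZ}, a Fourier coefficient along a unipotent group therefore vanishes if its character at $v$ is non-trivial on the stabilizer of every Lagrangian $L$.

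Let $\bar L$ be the image of $L\cap X^\perp$ in $X^\perp/X$; it is Lagrangian. The group $\exp(X(L\cap X^\perp))$ stabilizes $L$, and $\psi_y$ is trivial on it only if $Y\subset\bar L^\perp=\bar L$. This proves (1).

Let $Y$ be isotropic. Extend $\psi_y$ to $U(X)U(\tilde Y)$ so that it is trivial on $U(\tilde Y)$. The quotient of this group by $U(X)$ is $U(Y)\subset\Sp(X^\perp/X)$. We expand $\xi_y$ first along $\exp(YY)$ and then along $U(Y)/\exp(YY)$. At each step we must show that the coefficient for $\psi_y\eta$ vanishes when $\eta\neq1$. The Lagrangians with $Y\not\subset\bar L$ are treated as before. If $Y\subset\bar L$, then $\tilde Y=X+(\tilde Y\cap L)$. Consider the elements $\exp(ww')$ with $w\in\tilde Y\cap L$, where $w'\in\tilde Y$ in the first step and $w'\in\tilde Y^\perp$ in the second. They stabilize $L$, they lie in $U(\tilde Y)$, and their images generate the group on which $\eta$ is defined. So $\psi_y\eta$ is non-trivial on the stabilizer of $L$.
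\end{proof}

If $y$ is injective with isotropic image, (2) shows that $\xi_y$ is the Shalika coefficient, on $\GL(\tilde Y)$, of the constant term of $\xi$ along $U(\tilde Y)$. We also need the usual gauge estimate.

\begin{lem}\label{lem:gauge}
Let $\lambda$ be a continuous linear map from a smooth representation of moderate growth to a Hilbert space, with $\lambda(u\xi)=\psi_y(u)\lambda(\xi)$ for $u\in U(X)(\A)$. Let $\xi$ be $K^S$-fixed and $p\in P(X)(\A)$. Then $\lambda(p\xi)=0$ unless $p^{-1}y$ is integral outside $S$ and lies in a compact set, depending on the level of $\xi$, at the other finite places. Moreover there is $C$ such that $\|\lambda(p\xi)\|\ll_a\|p\|^C(1+\|p^{-1}y\|_\infty)^{-a}$ for every $a$, where the implied constant is a continuous seminorm of $\xi$.
\end{lem}

\begin{proof}
We have $\lambda(pu\xi)=\psi_{p^{-1}y}(u)\lambda(p\xi)$. At a finite place take $u$ fixing $\xi$. At the archimedean places differentiate in $u$ and use moderate growth.
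\end{proof}

\section{The residual tower}\label{sec:tower}

In this section we construct the kernels for the Siegel--Weil formula.

\begin{pro}\label{pro:tower}
There are representations $R_j$ of $\Sp(\VV_j\perp W)(\A)$ of type $\tau[N+2j]$, with $R_0=\Theta$, which have the following properties for $j\geq1$. The representation $R_j$ has cuspidal components only along $Q_j$. Its constant term along $Q_1$ is non-zero and lies in $\Ind(\tau\ab^{-(N+2j-1)/2}\otimes R_{j-1})$. For an isotropic subspace $L$ of dimension $2j$, its constant term along $U(L)$ is non-zero and lies in $\Ind(\Delta_j\ab^{-(N+j)/2}\otimes\Theta)$.
\end{pro}

The following lemma is used here to produce residues, and in the next section to exclude square-integrable forms.

\begin{lem}\label{lem:pole}
Let $\sigma$ be an irreducible square-integrable automorphic representation of a symplectic group, supported on $\tau$ and unramified outside a finite set $S'\supset S$. Let $s_1>1$, and suppose that all coordinates of all exponents of $\sigma$ lie in $(-s_1,s_1-1)$.
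\begin{enumerate}
\item The Eisenstein series induced from $\tau\ab^s\otimes\sigma$ have at most a simple pole at $s_1$, and their residues are square-integrable.
\item The function $L^{S'}(s,\sigma\times\tau)/L^{S'}(s+1,\sigma\times\tau)$ has at most a simple pole at $s_1$. If it has a pole, then some $K^{S'}$-fixed residue is non-zero.
\end{enumerate}
\end{lem}

\begin{proof}
Let $E(s)$ be the series of a standard section. The terms of its cuspidal components are obtained by inserting $s$ or $-s$ in an exponent $x$ of $\sigma$. A term containing $+s$ involves only intertwining operators on $\GL_4$ for $\tau\ab^s\times\tau\ab^{x_i}$, and their derivatives. These are holomorphic for $\re(s-x_i)>1$ by \cite{MW89}, hence at $s_1$. So every exponent of a polar Laurent coefficient of $E(s)$ at $s_1$ is obtained by inserting $-s_1$ in some $x$. All polar coefficients are therefore square-integrable.

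Suppose the pole has order $e\ge2$, with leading coefficients $E_{-e}$ and $E_{-e+1}$. At a place where everything is unramified, choose a spherical Hecke operator $T$ whose eigenvalue $c(s)$ on $E(s)$ has $c'(s_1)\ne0$. One of the first two power sums of the Satake parameter will do: up to a constant they are $(\beta^a+\beta^{-a})(q^{as}+q^{-as})$ for $a=1,2$, where $\beta^{\pm1}$ are the parameters of $\tau$. Then
\[
(T-c(s_1))E_{-e}=0,\qquad (T-c(s_1))E_{-e+1}=c'(s_1)E_{-e}\neq0 .
\]
This is impossible, because $T$ is a normal operator on $L^2$. This proves (1).

The constant term of $E(s)$ along $Q_1$ is the sum of the section, its image under the long intertwining operator $M(s)$, and terms whose first coordinate is some $x_1$. Since $x_1\ne-s_1$, a pole of the second term is not cancelled by the others. By the Gindikin--Karpelevich formula, on $K^{S'}$-fixed sections
\[
M(s)=\frac{L^{S'}(s,\sigma\times\tau)\,\zeta^{S'}(2s)}{L^{S'}(s+1,\sigma\times\tau)\,\zeta^{S'}(2s+1)}\bigotimes_{v\in S'}M_v(s).
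\]
No local operator $M_v(s)$ vanishes identically at $s_1$, as one sees on sections supported in the big cell. So (2) follows from (1).
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:tower}]
Suppose $\sigma=R_{j-1}$ is constructed. Put $M=N+2j-2$ and $s_1=\frac{M+1}2$. The coordinates of the exponent of $\sigma$ lie in $[-\frac{M-1}2,0)$, and
\[
\frac{L^S(s,\sigma\times\tau)}{L^S(s+1,\sigma\times\tau)}=\frac{L^S(s,\tau)}{L^S(s+1,\tau)}\cdot\frac{L^S(s-\frac{M-1}2,\tau\times\tau)}{L^S(s+\frac{M+1}2,\tau\times\tau)}
\]
has a pole at $s_1$. Lemma \ref{lem:pole} gives a non-zero square-integrable $K^S$-fixed residue. Let $R_j$ be an irreducible summand of the representation which it generates. Its Satake parameters show that it has type $\tau[M+2]$, and it has cuspidal components only along $Q_j$.

Let $v\notin S$. By the geometric lemma, the Jacquet module of $\mathrm I_{M+2}(\chi_v)$ along $Q_1$ has a filtration with three quotients. The group $\GL_2$ acts on two of them by characters, and the third is $\tau_v\ab^{-s_1}\otimes\mathrm I_M(\chi_v)$. Hence every exponent of $R_j$ begins with $-s_1$. Its constant term along $Q_1$ thus comes from the residue of $M(s)$ alone, and lies in $\Ind(\tau\ab^{-s_1}\otimes R_{j-1})$.

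By induction, the constant term along $Q_j$ lies in the representation induced from $\tau\ab^{-(N+2j-1)/2}\otimes\dots\otimes\tau\ab^{-(N+1)/2}\otimes\Theta$. So the constant term along $U(L)$, multiplied by $|\det|^{(N+j)/2}$, is square-integrable on $\GL(L)$ modulo the centre. It belongs to $\Delta_j$ by \cite{MW89}.
\end{proof}

\section{The Siegel--Weil formula}\label{sec:SW}

For $\xi\in R_j$ and $\theta\in\Theta$ put
\begin{equation}\label{eq:I}
\cI(\xi,\theta)(x)=\int_{[\Sp(W)]}\xi(x,h)\overline{\theta(h)}\,dh,\qquad x\in H_j(\A).
\end{equation}
Since $\theta$ is cuspidal, this converges to a function of uniform moderate growth. Let $\cI_P(\xi,\theta)$ be its constant term along $P$.

\begin{pro}\label{pro:SW}
Let $1\le j\le N$ and $s_0=\frac{N-j}2$, and let $\xi,\theta$ be $K^S$-fixed. Then $\cI_P(\xi,\theta)\in\rho_j(s_0)$. There is a $K^S$-fixed section $f_s$ such that $f_s$ and $E(f_s)$ are holomorphic at $s_0$, and
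\[
E(f_s)|_{s=s_0}=\cI(\xi,\theta),\qquad
f_{s_0}=\begin{cases}\frac12\,\cI_P(\xi,\theta)&\text{if }j=N,\\ \cI_P(\xi,\theta)&\text{if }j<N.\end{cases}
\]
\end{pro}

The section is not claimed to be standard. We need three lemmas.

\begin{lem}\label{lem:ct}
Let $X\subset\VV_j$ be isotropic. The constant term of $\cI(\xi,\theta)$ along $U(X)\cap H_j$ is obtained by replacing $\xi$ in \eqref{eq:I} by its constant term along $U(X)$.
\end{lem}

\begin{proof}
The constant term of $\xi$ along $U(X)\cap H_j$ is the sum of the $\xi_y$ over $y\in\Hom(X,W)$. We group the terms into $\Sp(W)(F)$-orbits and unfold. By Proposition \ref{pro:small}, only those $y$ with isotropic image $Y$ occur. The group $U(Y)\cap\Sp(W)$ is normal in the stabilizer of $y$ and lies in $U(X\oplus Y)$, so $\xi_y$ is invariant under its adelic points. For $y\ne0$ the orbit contributes zero, since $\theta$ is cuspidal.
\end{proof}

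The modulus characters of $H_j$ and of $\Sp(\VV_j\perp W)$ differ, and this adds $N$ to each coordinate of an exponent. So Proposition \ref{pro:tower} gives $\cI_P(\xi,\theta)\in\rho_j(s_0)$. Put
\[
\nu=\tfrac{N-1}2,\qquad x^0=(-\nu,-\nu+1,\dots,\nu).
\]

\begin{lem}\label{lem:none}
There is no irreducible square-integrable automorphic representation $\sigma$ of $H_N(\A)$ which is supported on $\tau$, has the Satake parameters of $\rho_N(0)$ at almost all places, and has all coordinates of its exponents in $[-\nu,\nu-1]$.
\end{lem}

\begin{proof}
For such a $\sigma$ and large $S'$, the quotient in Lemma \ref{lem:pole}(2) would be
\[
\frac{L^{S'}(s,\tau)}{L^{S'}(s+1,\tau)}\left(\frac{L^{S'}(s-\nu,\tau\times\tau)}{L^{S'}(s+\nu+1,\tau\times\tau)}\right)^2,
\]
which has a double pole at $s_1=\nu+1$.
\end{proof}

\begin{lem}\label{lem:aut}
For $j=N$, the function $\cI(\xi,\theta)$ is an automorphic form. It has a cuspidal component only along $Q_N$, with exponent $x^0$.
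\end{lem}

\begin{proof}
By Lemma \ref{lem:ct} and Proposition \ref{pro:tower}, $\cI=\cI(\xi,\theta)$ has cuspidal components only along the $Q_i$, $0\le i\le N$. On $\GL_2^i$ they belong to $\tau\ab^{-\nu}\otimes\dots\otimes\tau\ab^{-\nu+i-1}$.

Every function of uniform moderate growth is the sum of its projections to the cuspidal data. These projections are equivariant and preserve uniform moderate growth \cite[\S2.9]{BCZ}. Let $\cI_{\mathfrak X}$ be the projection to a datum $\mathfrak X$ with Levi subgroup $\GL_2^i\times H_{N-i}$, where $i<N$. Its cuspidal components have an infinitesimal character, and they determine it. So it is an automorphic form. Its only exponent is $(-\nu,\dots,-\nu+i-1)$, so it is square-integrable.

Suppose that $\cI_{\mathfrak X}\neq0$ for some $\xi,\theta$, and let $\sigma$ be an irreducible summand of the span of these forms. For almost all $v$ we get a non-zero map $\mathrm I_{3N}(\chi_v)\to\sigma_v\otimes\Theta_v$. The Satake parameter of $\sigma_v$ is then determined as in \cite[\S3]{Ik2}. Namely, filter $\mathrm I_{3N}(\chi_v)$ according to $t=\dim(L\cap W)$, where $L$ runs over the Lagrangians. The quotients are induced from
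\[
\chi_v|\det\nolimits_{N+t}|^{t/2}\otimes\chi_v|\det\nolimits_t|^{(N+t)/2}\otimes C_c^\infty(\Sp_{2N-2t}(F_v)),
\]
where $\GL_{N+t}\subset H_N$ and $\GL_t\subset\Sp(W)$. For every $t$, comparing cuspidal supports shows that the parameter of $\sigma_v$ is that of $\Theta_v$ together with the $\chi_v^{\pm1}\ab^a$, $a=-\nu,\dots,\nu$. This is the parameter of $\rho_N(0)$, which contradicts Lemma \ref{lem:none}.

So only the component along $Q_N$ remains, and $\cI$ has an infinitesimal character.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:SW} for $j=N$]
We use the following case of Franke's theorem \cite[Theorems 14 and 15]{Fr}. If the real parts of the cuspidal exponents of an automorphic form lie in the closed negative obtuse cone, then the form is a finite sum of derivatives, at unitary points, of Eisenstein series induced from square-integrable forms. By Lemma \ref{lem:aut} this applies to $\cI$.

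We may keep only the terms with the same cuspidal support as $\cI$ \cite[III.3.2]{MW}. The coordinates of $x^0$ lie in $\frac12+\Z$, and exactly two have absolute value $\frac12$. By \cite{MW89}, the inducing data therefore have at most one general linear factor, and this factor is $\Delta_a$ with $a$ even. Write $\cI=\sum_a\cI^{(a)}$ accordingly, with $\cI^{(0)}$ square-integrable.

By the shuffle rule, all partial sums of an exponent of $\cI^{(a)}$ are negative, except that the $a$-th may be zero. For $0<a<N$, an exponent whose $a$-th partial sum is zero occurs neither in $\cI$ nor in the other summands, and hence not in $\cI^{(a)}$. So $\cI-\cI^{(N)}$ is square-integrable. Its exponents are exponents of $\cI^{(N)}$ different from $x^0$. They are shuffles of two proper initial parts of $x^0$, so their coordinates lie in $[-\nu,\nu-1]$. Its Satake parameters are fixed by its cuspidal support. Lemma \ref{lem:none} now gives $\cI=\cI^{(N)}$.

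Let $\CT$ denote the constant Laurent coefficient at $s=0$. We have shown that $\cI=\CT E(f_s)$ for a section $f_s$, which may have a pole at $0$. Let $M(s):\rho_N(s)\to\rho_N(-s)$ be the intertwining operator. By the functional equation we may replace $f_s$ by $\frac12(f_s+M(-s)f_{-s})$. Then
\begin{equation}\label{eq:even}
M(s)f_s=f_{-s},\qquad E(f_s)=E(f_{-s}).
\end{equation}
Taking the part with exponent $x^0$ of the constant term along $P$, we get
\[
\cI_P=\CT(f_s+M(s)f_s)=2\CT f_s.
\]
A pole of $f_s$ of order $e>0$ would put $(\log|\det|)^e$ into the right side, whereas $\cI_P\in\rho_N(0)$. So $f_s$ is holomorphic at $0$ and $f_0=\frac12\cI_P$. Finally $E(f_s)$ is holomorphic at $0$, because Eisenstein series with square-integrable data are regular on the unitary axis.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:SW} for $j<N$]
Put $i=N-j$. Taking the constant term along $Q_i$ and restricting it to $\Sp(\VV_j\perp W)$ is a non-zero equivariant map $R_N\to R_j$, hence a surjective one. Let $\tilde\xi$ map to $\xi$, and let $\tilde f_s$ be the section just constructed for $\tilde\cI=\cI(\tilde\xi,\theta)$. By Lemma \ref{lem:ct}, the constant term $\tilde\cI_{Q_i}$ restricts to $\cI(\xi,\theta)$ on $H_j$.

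The constant term of $E(\tilde f_s)$ along $Q_i$ is a sum of terms whose exponents on $\GL_2^i$ are shuffles of initial parts of $x^0+s$ and $x^0-s$. The term $B(s)$ which uses only $x^0+s$ comes from the identity of the Weyl group. Its restriction to $H_j$ is $E(f'_{s+s_0})$, where $f'_{s+s_0}\in\rho_j(s+s_0)$ is the restriction of the constant term of $\tilde f_s$ along $\GL_2^i\times\GL_{2j}$. By \eqref{eq:even}, the term which uses only $x^0-s$ is $B(-s)$. At $s=0$ the exponent of any other term contains $-\nu$ twice, so it is not an exponent of $\tilde\cI$. Hence
\[
\tilde\cI_{Q_i}=\CT(B(s)+B(-s))=2\CT B(s).
\]
As before, the absence of logarithms on the left shows that $B(s)$ is holomorphic at $0$. So $f_s=2f'_s$ satisfies $E(f_s)|_{s=s_0}=\cI(\xi,\theta)$. Also $f_{s_0}=\cI_P(\xi,\theta)$, because $2\tilde f_0=\tilde\cI_P$. Here and for $j=N$, we average the section over $K^S$ at the end.
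\end{proof}

\section{Unfolding}\label{sec:unfold}

From now on $j=m$, so that $s_0=n$, and we write $R=R_m$. In this section we compute the doubling integral of $\cI(\xi,\theta)$.

Identify $V_2\perp W_2$ with $W$. For $\xi\in R$ put
\[
\lambda_0(\xi)=\xi_{y_0}|_{\Sp(W)},\qquad \lambda_1(\xi)=\xi_{y_1}|_{\Sp(V_2\perp W_2)},\qquad \lambda_2(\xi)=\xi_{y_2}|_{\Sp(W)} .
\]
The first two coefficients are taken along $U(X)$ and the third along $U(X')$. By Propositions \ref{pro:small} and \ref{pro:tower}, each is a Shalika coefficient of an element of $\Ind(\Delta_m\ab^{-(N+m)/2}\otimes\Theta)$. So the $\lambda_i$ are continuous equivariant maps $R\to\Theta$, non-zero on $K^S$-fixed vectors, and Lemma \ref{lem:gauge} applies to them. Since $\Theta$ is irreducible, $\lambda_1(R^{K^S})$ contains every $K$-finite vector of $\Theta^{K^S}$.

The group $U_1$ acts simply transitively on the maps $X\to V\perp W$ with isotropic image and $X''$-component $y_0$. Write
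\[
u^{-1}y_0=y_0+A(u)+w(u),\qquad A(u):X\to X',\quad w(u):X\to W .
\]
The fibre $A(u)=A_0$ consists of the isotropic maps $\iota+w$. By Witt's theorem these are the $h^{-1}y_1$ with $h\in\Sp(W)$. So this fibre is $\Omega=G'\backslash\Sp(W)$.

The form $\omega=du/dA$ on $\Omega$ is rational and invariant. Hence $\prod_v|\omega|_v$ is the quotient of the Tamagawa measures. The map $u\mapsto A(u)$ is smooth over $\Z$ along $\Omega$, because the map sending $w$ to its alternating Gram matrix is smooth at every split embedding. Counting points over the residue field, we obtain for $v\notin S$
\begin{equation}\label{eq:vol}
\operatorname{vol}\Omega(\cO_v)=\prod_{i=N-r+1}^N(1-q_v^{-2i}).
\end{equation}

\begin{pro}\label{pro:unfold}
For $K^S$-fixed $\xi\in R$ and $\theta\in\Theta$,
\[
\cZ(\cI(\xi,\theta))=\prod_{i=N-r+1}^N\zeta^S(2i)^{-1}\int_{\Omega(F_S)}\pair{\cM(\lambda_1(h\xi),\phi_1)}{\cM(h\theta,\phi_2)}\,|\omega|_S .
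\]
\end{pro}

\begin{proof}
The $(U,\psi_\iota)$-coefficient of $\xi$ is the sum of the $\xi_{\iota+w}$ over $w\in\Hom(X,W)$. The sum of the absolute values has moderate growth, which justifies the steps below. By Proposition \ref{pro:small}(1), only the orbit of $y_1$ contributes. Hence
\[
\cI(\xi,\theta)_\iota(g_1,g_2)=\int_{G'(F)\backslash\Sp(W)(\A)}\xi_{y_1}((g_1,g_2),h)\overline{\theta(h)}\,dh .
\]
The element $((g_1,1),g_1)$ acts diagonally on $X\oplus y_1(X)$ and trivially on $V_2\perp W_2$. So $\xi_{y_1}$ is left invariant under it. We replace $h$ by $g_1h$ and integrate first over $[G']$. This gives
\[
\cI(\xi,\theta)_\iota(g_1,g_2)=\int_{\Omega(\A)}\int_{[G']}\lambda_1(h\xi)(g_2,g')\,\overline{(h\theta)(g_1,g')}\,dg'\,dh .
\]
Integrating against $\phi_2(g_1)\overline{\phi_1(g_2)}$ gives the integral in the statement, taken over $\Omega(\A)$. At $v\notin S$ the integrand is supported on $\Omega(\cO_v)$, by Lemma \ref{lem:gauge}. This set is a single $K_v$-orbit, and we conclude by \eqref{eq:vol}.
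\end{proof}

\section{Continuation of the local integrals}\label{sec:local}

In this section we fix $v\in S$ and omit it from the notation. Let $\Delta$ be the local component of $\Delta_m$, with its unitary norm, and let $\ell$ be its Shalika functional. We let $f_s$ be the standard section attached to a smooth function $f$ on $K$. The symbol $\|\cdot\|_*$ denotes a continuous seminorm which may change from line to line. At a finite place we work at a fixed level.

For $g\in G$ write $(1,g)=pk$, where $p\in P(X')\cap\Sp(V)$ and $k$ lies in a maximal compact subgroup $K_V$ of $\Sp(V)$. Put $D(g)=|\det p|_{X'}|$. Its inverse is the norm of the Pl\"ucker vector of the graph of $g^{-1}$, so $D(g)\ll\|g\|^{-1}$.

\begin{pro}\label{pro:local}
There is $\varepsilon>0$ such that $f\mapsto D^{-s-\varepsilon}\Phi(f_s;\cdot)$ extends from $\re s\gg0$ to a holomorphic family of continuous maps into $L^2(G)$ on the half plane $\re s>-\varepsilon$.
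\end{pro}

We note two consequences. First, the continuation commutes with right translation by $G$. By Sobolev's lemma, $\Phi(f_s;g)$ is therefore smooth in $g$, holomorphic in $s$ and continuous in $f$. Second, if $c$ is a $K$-finite tempered matrix coefficient, then $cD^\eta\in L^2(G)$ for every $\eta>0$. So for tempered $\pi$ the integral over $G$ which defines $Z(f_s)$ converges absolutely and is holomorphic for $\re s>-\varepsilon$.

For $t\in\GL(X'')$, let $\hat t\in\Sp(V)$ act by $t$ on $X''$ and dually on $X'$. Put
\[
\ell_t(e)=|\det t|^{-m/2}\,\ell(\Delta(\hat t)^{-1}e),\qquad e\in\Delta .
\]
This functional transforms under $\exp(XX')$ by $\psi_{ty_0}$. Let $dt$ be additive Haar measure. At finite places, part (1) below is contained in the work of Lapid and Mao \cite{LM}.

\begin{lem}\label{lem:kir}
\begin{enumerate}
\item We have $\int|\ell_t(e)|^2dt\ll\|e\|^2$.
\item There is $\delta>0$ such that $\int_C|\ell_t(e)|^2|\det t|^{-2\delta}dt\ll\|e\|_*^2$ for every compact $C\subset\mathrm{End}(X'')$.
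\end{enumerate}
\end{lem}

\begin{proof}
The group $\GL(X'')$ acts simply transitively on the open set of characters $\psi_{ty_0}$ of $\exp(XX')$. By Mackey's theorem, the corresponding spectral subspace of the completion of $\Delta$ is $L^2(\GL(X''),\mathcal K)$ for a Hilbert space $\mathcal K$. Evaluation at $1$ is continuous on smooth vectors, has dense image and is $\psi_{y_0}$-equivariant. By the uniqueness of $\ell$, we have $\dim\mathcal K\le1$ and the evaluation is a multiple of $\ell$. If $\mathcal K$ were zero, every Schwartz function on $XX'$ whose Fourier transform is supported in the open set would kill $\Delta$, and $\ell$ would vanish. So on the open set the spectral measure $\mu_e$ of $e$ is a fixed positive multiple of $|\ell_t(e)|^2dt$. This proves (1).

The representation $\Delta$ is a quotient of $\tau\ab^{(m-1)/2}\times\dots\times\tau\ab^{-(m-1)/2}$, and the exponent of the unitary generic representation $\tau$ is less than $\frac12$. Matrix coefficients of smooth vectors in such an induced representation are bounded by the spherical function with the same real parameter; this follows from the tempered case \cite{CHH,Su}. So there is $0<\vartheta<1$ such that those of $\Delta$ are $O(|a|^{(m-1+\vartheta)-(2m-1)})$ at $\mathrm{diag}(a,1,\dots,1,a^{-1})$, for $|a|\geq1$. For a unit vector $x\in X$ and for $x'\in X'$, the element $\exp(xx')$ is a transvection of $L_0$. Hence
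\[
|\pair{\Delta(\exp xx')e}{e}|\ll(1+\|x'\|)^{-m+\vartheta}\|e\|_*^2 .
\]
Here norms are normalized so that a ball of radius $\eta$ in $F^m$ has volume $\asymp\eta^m$. The left side is the absolute value of $\int\psi(\pair{ty_0x}{x'})\,d\mu_e(t)$. We average over $x'$ against a Schwartz function of scale $\eta^{-1}$ with non-negative Fourier transform, and get
\[
\mu_e\{t:\|ty_0x\|\ll\eta\}\ll\eta^{m-\vartheta}\|e\|_*^2 .
\]
If $t\in C$ and $|\det t|\le\eta^m$, then $\|ty_0x\|\ll\eta$ for some unit vector $x$. We may take $x$ in an $\eta$-net of the projective space of $X$, which has $O(\eta^{1-m})$ points. So these $t$ have measure $\ll\eta^{1-\vartheta}\|e\|_*^2$. A dyadic sum gives (2) for $2\delta<(1-\vartheta)/m$.
\end{proof}

For $A\in\Hom(X,X')$ and $\re s\gg0$, consider the vector-valued integral
\[
f_s^\natural(A)=\int_{U_0}f_s(u)\psi_A(u)^{-1}du .
\]

\begin{lem}\label{lem:jac}
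For invertible $A$, the integral $f_s^\natural(A)$ extends holomorphically to $\re s>-\frac12$, with values in the Hilbert completion of $\Delta$. On closed vertical strips it is $O((1+|s|)^C\|f\|_*)$, locally uniformly in $A$.
\end{lem}

\begin{proof}
Let $L_1=X\oplus X''$. The group $\exp(L_1L_1)$ is opposite to the unipotent radical of $P$, and its characters $\psi_T$ are indexed by the symmetric forms $T$ on $L_1$. Let $a(u)$ be the absolute value of the determinant on $L_0$ of the $P$-part of $u$ in the Iwasawa decomposition. Then $\|f_s(u)\|\le\|f\|_*\,a(u)^{\re s+m+1/2}$. By the Gindikin--Karpelevich formula, $a^\sigma$ is integrable on $\exp(L_1L_1)$ for $\sigma>2m$. So for $\re s>-\frac12$ the restriction of $f_s$, and its Fourier transform $\hat f_s(T)$, are square-integrable and holomorphic in $s$.

Fix a split non-degenerate form $T_0$. For $\alpha\in C_c(\GL(L_1))$ and $\re s\gg0$ we have
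\[
\widehat{\alpha*f_s}(T_0)=\int\alpha(h)\,|\det h|_{L_1}|^{m+\frac12-s}\,\Delta(h)\hat f_s(h^{-1}T_0)\,dh .
\]
The map $h\mapsto h^{-1}T_0$ is a submersion, so the right side is bounded in terms of $\|\hat f_s\|_{L^2}$. The delta function on $\GL(L_1)$ is a finite sum $\sum\alpha_i*D_i$, with $\alpha_i\in C_c$ and $D_i$ in the enveloping algebra. (At a finite place use instead the idempotent of a small subgroup.) Hence $\hat f_s(T_0)$ extends to $\re s>-\frac12$, with a bound of the stated form.

Let $T(A,B)$ be the form which vanishes on $X$, is given by $A$ on $X\times X''$, and equals $B$ on $X''$. It is $hT_0$ for some $h$ of polynomial size in $B$. So $\hat f_s(T(A,B))$ also extends, with polynomial growth in $B$. Differentiating $f_s$ along $X''X''$ multiplies it by the coordinates of $B$, so it decreases rapidly in $B$. At a finite place it has compact support in $B$. For $\re s\gg0$, Fourier inversion gives $f_s^\natural(A)=\int\hat f_s(T(A,B))\,dB$. This formula provides the continuation.
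\end{proof}

For $y=ty_0+A\in\Hom(X,V)$ with $t=t(y)$ invertible, and for $\re s\gg0$, put
\[
J_y(f_s)=\ell_t(f_s^\natural(A))=\int_{\exp(XX')\backslash U}\ell_t(f_s(u))\psi_y(u)^{-1}du .
\]
Then $\Phi(f_s;g)=J_\iota((1,g)f_s)$. For $p\in P(X')\cap\Sp(V)$ and $b\in\GL(X)$, a change of variable gives
\begin{equation}\label{eq:equiv}
J_{py}(pf_s)=|\det p|_{X'}|^{s+\frac{m+1}2}J_y(f_s),\qquad J_{by}(bf_s)=c_s(b)J_y(f_s),
\end{equation}
where $c_s$ is a character. In the first formula the section, the Jacobian and the normalization of $\ell_t$ contribute the exponents $s+m+\frac12$, $-m$ and $\frac m2$. The second formula uses that the stabilizer of $y_0$ in $\GL(X)\times\GL(X'')$ acts on $\ell$ by a character.

\begin{proof}[Proof of Proposition \ref{pro:local}]
Let $\cY\subset\Hom(X,V)$ be a compact set on which $A$ is invertible; $t$ may be singular on it. By Lemmas \ref{lem:kir}(1) and \ref{lem:jac}, the function $y\mapsto J_y(f_s)$ extends holomorphically to $\re s>-\frac12$ with values in $L^2(\cY)$, and it has polynomial growth in vertical strips.

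Choose $\sigma_1$ so large that, for $\re s\ge\sigma_1$, the integral $f_s^\natural(A)$ converges in the seminorm of Lemma \ref{lem:kir}(2). There $|\det t|^{-\delta}J_y(f_s)$ is bounded in $L^2(\cY)$. Put $\delta'=\delta/(\sigma_1+\frac14)$. We apply the three lines theorem on $-\frac14\le\re s\le\sigma_1$ to
\[
e^{s^2}|\det t|^{-\delta'(s+1/4)}J_y(f_s),
\]
restricted to $|\det t|\ge\eta$, and let $\eta\to0$. With $\varepsilon=\frac18\min(\delta',1)$ we obtain
\begin{equation}\label{eq:weighted}
\int_{\cY}|J_y(f_s)|^2|\det t|^{-2\varepsilon}dy\ll\|f\|_*^2,
\end{equation}
locally uniformly for $\re s>-\varepsilon$. So $J_\cdot(f_s)$ is holomorphic there with values in this weighted space.

Now let $(1,g)=pk$. Since $(1,g)$ fixes $\iota$, we have $\iota=pk\iota$ and $|\det t(k\iota)|=D(g)$. By \eqref{eq:equiv},
\[
\Phi(f_s;g)=D(g)^{s+\frac{m+1}2}J_{k\iota}(kf_s).
\]
The group $G$ is open and dense in the variety of Lagrangians of $V$, and $D(g)^{m+1}dg$ is the $K_V$-invariant measure on that variety. So we must continue the function
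\[
h\longmapsto|\det t(h\iota)|^{-\varepsilon}J_{h\iota}(hf_s)
\]
with values in $L^2_{\rm loc}(\Sp(V))$. It transforms on the left by a character of $P(X')\cap\Sp(V)$. By compactness it is enough to work near one point $h_0$ of each coset. This parabolic subgroup is transitive on the Lagrangians transverse to $X'$. So we can choose $h_0$ with $h_0V_1$ transverse to $X''$, which means that $h_0\iota$ has invertible $A$-component.

Let $\cY$ be a small compact neighbourhood of $h_0\iota$. For $b\in\GL(X)$ near $1$,
\[
J_{h\iota}(hf_s)=c_s(b)^{-1}J_{bh\iota}(bhf_s).
\]
The map $(b,h)\mapsto bh\iota$ is a submersion to $\Hom(X,V)$, since the injections with non-degenerate image form one open orbit. Apply \eqref{eq:weighted} to the derivatives of $xf_s$, for $x$ in a compact subset of $H$. By Sobolev's lemma, $(y,x)\mapsto J_y(xf_s)$ is then holomorphic in $s$ as a weighted $L^2$-function of $y$ with values in the continuous functions of $x$. We may therefore substitute $y=bh\iota$ and $x=bh$, and average over $b$. This gives the required continuation.
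\end{proof}

\section{The Siegel--Weil section}\label{sec:section}

By Section \ref{sec:local}, taken over all places of $S$, the map $f\mapsto\Phi(f;\cdot)$ is defined on the $K^S$-fixed vectors of $\rho_m(n)$. It is continuous into
\[
\mathcal L=L^2(G(F_S),D^{-2\varepsilon}dg),\qquad D=\prod_{v\in S}D_v .
\]
In this section we evaluate it on the Siegel--Weil section.

\begin{pro}\label{pro:section}
For $K^S$-fixed $\xi\in R$ and $\theta\in\Theta$, and for $g\in G(F_S)$,
\[
\Phi(\cI_P(\xi,\theta);g)=\int_{\Omega(F_S)}\pair{g\lambda_1(h\xi)}{h\theta}\,|\omega|_S .
\]
\end{pro}

We first compare the three maps $\lambda_i$.

\begin{lem}\label{lem:exchange}
\begin{enumerate}
\item For $K^S$-fixed $\xi$ we have
\[
\int_{\exp(XX)(F_S)}\lambda_2(z\xi)\,dz=\int_{U_1(F_S)}\lambda_0(u\xi)\,du .
\]
\item Let $\gamma\in U_1(F)$ satisfy $\gamma^{-1}y_0=y_1$. Then $\lambda_0(\gamma\xi)=\lambda_1(\xi)$.
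\end{enumerate}
\end{lem}

\begin{proof}
Consider the Fourier coefficient of $\xi$ along $\exp(XX)\times\exp(XX')\times U_1$, for the character which is $\psi_\iota$ on the middle factor and trivial on the other two. We compute it at $h\in\Sp(W)(\A)$ in two ways.

The last two factors lie in $U(X')$. Integration over them gives the sum of the $\xi_{y_2+B}$ over $B\in\Hom(X',X)$. By Proposition \ref{pro:small}(1) only the isotropic maps $y_2+B$ occur, and $\exp(XX)(F)$ permutes them simply transitively. So the coefficient is $\int_{\exp(XX)(\A)}\xi_{y_2}(zh)\,dz$.

The first two factors lie in $U(X)$. Integration over them gives the sum of the $\xi_y$ over the isotropic $y$ with $X''$-component $y_0$. So the coefficient is also $\int_{U_1(\A)}\xi_{y_0}(uh)\,du$.

The element $h$ commutes with $z$ and normalizes $U_1$, preserving its measure. By Lemma \ref{lem:gauge}, both integrands decrease rapidly and are supported on integral points outside $S$. This proves (1).

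For $h\in\Sp(W)(\A)$ we have $\lambda_0(\gamma\xi)(h)=\xi_{y_1}(\gamma^{-1}h\gamma)$. Put $\tilde Y=X\oplus y_1(X)$. The element $\gamma^{-1}h\gamma$ fixes $\tilde Y$ pointwise. By Proposition \ref{pro:small}(2), only its action on $\tilde Y^\perp/\tilde Y=V_2\perp W_2$ matters. For $w\in W$, the vector $\gamma^{-1}w$ is the element of $w+X'$ orthogonal to $y_1(X)$. It equals $w$ if $w\in W_2$. If $w\in W_1$, it is $(w,w,w)\in V_1\perp V_2\perp W_1$, which is congruent to $(0,w,0)$ modulo $\tilde Y$. So $\gamma^{-1}$ induces our identification of $W$ with $V_2\perp W_2$. This proves (2).
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:section}]
Replacing $\xi$ by $(1,g)\xi$, we may assume that $g=1$. Both sides are continuous, so we may take $\xi$ and $\theta$ to be $K$-finite. Let $f_s$ be the standard section with $f_n=\cI_P(\xi,\theta)$.

The orbit of $\iota$ under $\GL(X)\times(P(X')\cap\Sp(V))$ is open. So by \eqref{eq:equiv} and Proposition \ref{pro:local}, for $A$ near $A_0$ the function $J_{y_0+A}(f_s)$ extends holomorphically to $\re s>-\varepsilon$ and is continuous in $A$. Its value at $A_0$ is $\Phi(f_s;1)$.

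Let $\alpha$ be a test function on $\Hom(X,X')(F_S)$ supported near $A_0$. For $x\in\exp(XX'')(F_S)$ put $\hat\alpha(x)=\int\alpha(A)\psi_A(x)^{-1}dA$. For $\re s\gg0$,
\begin{equation}\label{eq:test}
\int\alpha(A)J_{y_0+A}(f_s)\,dA=\int_{\exp(XX'')(F_S)}\hat\alpha(x)\int_{\exp(XX)(F_S)}\cW(f_s)(zx)\,dz\,dx .
\end{equation}
The functional $f\mapsto\cW(f)(1)$ is $(U(X')\cap H,\psi_{y_2})$-equivariant. By Lemma \ref{lem:gauge}, the inner integral converges for every $s$ and has polynomial growth in $x$, locally uniformly in $s$. So the right side is entire, and \eqref{eq:test} holds at $s=n$.

By Lemma \ref{lem:ct} and Proposition \ref{pro:small}(2), $\cW(f_n)(zx)=\pair{\lambda_2(zx\xi)}{\theta}$. By Lemma \ref{lem:exchange}(1), the inner integral at $s=n$ is
\[
\int_{U_1(F_S)}\pair{\lambda_0(ux\xi)}\theta\,du=\int_{U_1(F_S)}\psi_{A(u)}(x)\pair{\lambda_0(u\xi)}\theta\,du .
\]
By Fourier inversion, the right side of \eqref{eq:test} is $\int\alpha(A(u))\pair{\lambda_0(u\xi)}\theta\,du$. The function $\pair{\lambda_0(u\xi)}\theta$ decreases rapidly, so its integral over the fibre $A(u)=A$ is continuous near $A_0$. As $\alpha$ is arbitrary,
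\[
\Phi(f_n;1)=\int_{A(u)=A_0}\pair{\lambda_0(u\xi)}\theta\,|\omega|_S .
\]
The point of this fibre attached to $h\in\Sp(W)(F_S)$ is $u=h^{-1}\gamma h$. By Lemma \ref{lem:exchange}(2), the integrand there is $\pair{\lambda_0(\gamma h\xi)}{h\theta}=\pair{\lambda_1(h\xi)}{h\theta}$.
\end{proof}

\section{The inner product formula}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mathcal V$ be the completed tensor product of $R^{K^S}$ with the complex conjugate of $\Theta^{K^S}$. It is a smooth representation of $\Sp(W)(F_S)$, acting diagonally. Define continuous linear maps $\mathsf p$ and $\mathsf c$ on $\mathcal V$, with values in $\mathbb C$ and in the continuous functions on $G(F_S)$, by
\[
\mathsf p(\xi\otimes\bar\theta)=\pair{\cM(\lambda_1(\xi),\phi_1)}{\cM(\theta,\phi_2)},\qquad
\mathsf c(\xi\otimes\bar\theta)(g)=\pair{g\lambda_1(\xi)}{\theta}.
\]
Both are $G'(F_S)$-invariant. Propositions \ref{pro:unfold} and \ref{pro:section} concern their averages over $\Omega(F_S)$, and we first remove the averaging.

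Let $\alpha\in C_c^\infty(\Sp(W)(F_S))$, and let $\alpha^\flat\in C_c^\infty(\Omega(F_S))$ be its integral along $G'(F_S)$. The variety $\Omega$ is closed in $\Hom(X,W)$. So there is a Schwartz function $\beta$ on $(XW)(F_S)$ with
\[
\int\beta(x)\psi_{h^{-1}y_1}(\exp x)\,dx=\alpha^\flat(h).
\]
Put $\xi^\beta=\int\beta(x)\exp(x)\xi\,dx$. Then $\lambda_1(h\xi^\beta)=\alpha^\flat(h)\lambda_1(h\xi)$, and the two propositions give
\begin{align}
\mathsf p(\alpha*(\xi\otimes\bar\theta))&=\prod_{i=N-r+1}^N\zeta^S(2i)\cdot\cZ(\cI(\xi^\beta,\theta)),\label{eq:p}\\
\mathsf c(\alpha*(\xi\otimes\bar\theta))&=\Phi(\cI_P(\xi^\beta,\theta);\cdot).\label{eq:c}
\end{align}

By \eqref{eq:c}, the map $e\mapsto\mathsf c(\alpha*e)$ is continuous from $\mathcal V$ to $\mathcal L$. By the Dixmier--Malliavin theorem \cite{DM}, every element of $\mathcal V$ is a finite sum of elements $\alpha*e$. So $\mathsf c(\mathcal V)\subset\mathcal L$. Since $\pi_v$ is tempered for $v\in S$, the integral
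\[
\mathsf z(e)=\int_{G(F_S)}\mathsf c(e)(g)\overline{\pair{g\phi_1}{\phi_2}}\,dg
\]
converges absolutely, and $e\mapsto\mathsf z(\alpha*e)$ is continuous. Choose $\xi_1\in R^{K^S}$ with $\lambda_1(\xi_1)=\theta_1$. Then $Z_S=\mathsf z(\xi_1\otimes\bar\theta_2)$, so $Z_S$ converges absolutely.

Let $\xi,\theta$ be $K$-finite and $K^S$-fixed, and let $f_s$ be the section of Proposition \ref{pro:SW}. By Section \ref{sec:local}, the identity \eqref{eq:CFGK} continues meromorphically to $\re s>-\varepsilon$. At $s=n$ its left side is holomorphic, with value $\cZ(\cI(\xi,\theta))$. The factor $Z(f_s)$ is holomorphic there, with value $\kappa Z(\cI_P(\xi,\theta))$. The number $d^S(n)$ is finite and non-zero.

Suppose $Z_S\ne0$ for some vectors. Then $\mathsf z(\alpha*e)\ne0$ for some $\alpha$ and some pure tensor $e$. By \eqref{eq:c} and density, $Z(\cI_P(\xi,\theta))\ne0$ for some $K$-finite $\xi,\theta$. Now \eqref{eq:CFGK} shows that $L^S(s,\pi\times\tau)$ is holomorphic at $n+\frac12$. This proves (1).

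Whenever $L^S(s,\pi\times\tau)$ is holomorphic at $n+\frac12$, we obtain
\[
\cZ(\cI(\xi,\theta))=\kappa\,\frac{L^S(n+\frac12,\pi\times\tau)}{d^S(n)}\,Z(\cI_P(\xi,\theta)).
\]
Both sides are continuous, so this holds for smooth vectors, and in particular for $\xi^\beta$. By \eqref{eq:p} and \eqref{eq:c},
\[
\mathsf p=\kappa\,\frac{L^S(n+\frac12,\pi\times\tau)}{d^S(n)}\prod_{i=N-r+1}^N\zeta^S(2i)\cdot\mathsf z
\]
on all the vectors $\alpha*e$, hence on $\mathcal V$. Evaluating at $\xi_1\otimes\bar\theta_2$ gives (2).
\end{proof}

\section{Application}\label{sec:app}

\begin{proof}[Proof of Theorem \ref{thm:ikeda}]
Take $F=\mathbb Q$ and $S=\{\infty\}$. Let $\tau$ correspond to $\ff$, and let $\theta$ and $\phi$ be the adelic forms of $\FF$ and $\bg$. They generate irreducible cuspidal representations $\Theta$ and $\pi_\bg$ \cite{NPS}, and $\Theta$ has type $\tau[N]$ by \cite{Ik1}. Since $l>r$, the real component of $\pi_\bg$ is a holomorphic discrete series. So Theorem \ref{thm:main} applies. In this proof $\pi$ denotes the number.

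In any degree, the normalized matrix coefficient of a lowest weight vector of weight $l$ is
\[
\begin{pmatrix}a&b\\c&d\end{pmatrix}\longmapsto\det\Big(\frac{a+d+i(c-b)}2\Big)^{-l}.
\]
So the normalized coefficient of $\theta$ restricts on $G(\mathbb R)$ to that of $\phi$. Put $x=k+n$. By Hua's integral \cite[\S6]{Kl}, the square of its absolute value has integral
\[
c=\int_{\mathfrak H_r}(\det Y)^l\Big|\det\frac{Z+i}{2i}\Big|^{-2l}d\mu=\frac{(4\pi)^{r(r+1)/2}}{\Pi},
\]
where
\[
\Pi=\prod_{0\le i<r}(x+i)\prod_{0\le j<i<r}(2x+i+j).
\]
Let $v_j=2\prod_{i=1}^j\pi^{-i}\Gamma(i)\zeta(2i)$ be the volume of $\Sp_{2j}(\Z)\backslash\mathfrak H_j$. The Tamagawa number is $1$, and $-1$ acts trivially on $\mathfrak H_r$. So our measure on $G(\mathbb R)$ induces $2v_r^{-1}d\mu$ on $\mathfrak H_r$. Hence
\[
Z_S=\frac{(\FF,\FF)}{v_N}\,\frac{(\bg,\bg)}{v_r}\,\frac{2c}{v_r}\ne0,\qquad
\|\cM(\theta,\phi)\|^2=\frac{(\FF_\bg,\FF_\bg)}{v_r^2\,v_{N-r}} .
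\]
By Theorem \ref{thm:main}, $L(s,\st(\bg)\otimes\ff)$ is holomorphic at $k+n$, and
\begin{equation}\label{eq:finite}
\frac{(\FF_\bg,\FF_\bg)}{(\FF,\FF)(\bg,\bg)}=2\kappa\,\frac{(4\pi)^{r(r+1)/2}}{\Pi}\prod_{j=N-r+1}^N\frac{\pi^j}{\Gamma(j)}\cdot\frac{L(k+n,\st(\bg)\otimes\ff)}{d^S(n)} .
\end{equation}
The quotient of the gamma factors on the right side of \eqref{eq:classical} is
\[
\frac{\GC(x)}{\GC(x+r)}\prod_{i=0}^{r-1}\frac{\GC(2x+i)}{\GC(2x+2i)}\prod_{j=N-r+1}^N\frac1{\GC(j)}
=\frac{(2\pi)^{r(r+1)/2}}{\Pi}\prod_{j=N-r+1}^N\frac{(2\pi)^j}{2\Gamma(j)} .
\]
The constant in \eqref{eq:finite} is this number times $2\kappa\cdot2^{-r(2n+r-1)}$. This proves \eqref{eq:classical}.

By the theorem of Katsurada and Kawamura \cite{KK}, the quotient $(\FF,\FF)/(\bh,\bh)$ equals
\[
\Lambda(k+n+r,\ff)\prod_{i=1}^{n+r}\tilde\xi(2i)\prod_{i=2}^{n+r}\tilde\Lambda(2i-1,\Ad\,\ff)
\]
times a power of $2$ which depends only on $k$ and $n+r$. Together with \eqref{eq:classical} and Rankin's formula $\tilde\Lambda(1,\Ad\,\ff)=2^{2k}(\ff,\ff)$, this gives \eqref{eq:ikeda}.
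\end{proof}

Finally, let $F$ be totally real, and let $\Theta$ be generated by a holomorphic Ikeda--Yamana lift of degree $N$, in the setting of \cite{At}. For large $S$ it has type $\tau[N]$, where $\tau$ is the twist by $\chi_{-1}^{N/2}$ of the representation called $\tau$ there. At a finite place, $\Theta_v$ is induced from a unitary character of the Siegel parabolic subgroup. At a real place it has scalar lowest weight $k_v+n+r$, with $k_v\geq1$. The following is Atobe's non-vanishing conjecture \cite{At} for tempered forms of integral weight.

\begin{cor}\label{cor:atobe}
Let $\pi$ be an irreducible cuspidal representation of $\Sp_{2r}(\A)$ generated by holomorphic forms of weight $(k_v+n+r)_v$ and any level. Assume that $\pi$ is tempered at the finite places. If $n\ge1$, the Miyawaki lift of the holomorphic forms in $\pi$ by those in $\Theta$ is non-zero. If $n=0$, it is non-zero if and only if $L^S(\frac12,\pi\times\tau)\ne0$.
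\end{cor}

\begin{proof}
For pure tensors, $Z_S$ is a product of local integrals. At a real place, the integral for the lowest weight vectors is positive, as above.

Let $v\in S$ be finite. A Lagrangian $L\subset W$ with $L\cap W_1=0$ is given by the $2n$-dimensional isotropic subspace $L'=L\cap W_2$ and an anti-isometry from $W_1$ onto $(L'^\perp\cap W_2)/L'$. So these Lagrangians form an open set which is a principal $G(F_v)$-bundle. In a local trivialization, let $\theta_v$ be the characteristic function of $K_0\times B$. Here $B$ is compact and open in the base, and $K_0$ is a compact open subgroup fixing some $\phi_v\ne0$. Then $\pair{g\theta_v}{\theta_v}$ is a positive multiple of the characteristic function of $K_0$, and the local integral is positive.

By Theorem \ref{thm:main}, the lift is therefore non-zero if and only if $L^S(n+\frac12,\pi\times\tau)\ne0$. This condition does not depend on $S$, because the unramified factors are finite and non-zero at $n+\frac12$. For $n\ge1$ the Euler product converges absolutely at this point.
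\end{proof}

\end{document}
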